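\documentclass[12pt]{article}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\newcommand{\gt}{\mathfrak}
\newcommand{\rl}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\nub}{\operatorname{nub}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\head}[1]{\par\bigskip\begin{center}{\large\bf #1}\end{center}\nopagebreak}

\begin{document}

\begin{center}
{\Large\bf Locally compact Gelfand pairs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip2ex

Let $G$ be a locally compact group and $K\subset G$ a compact subgroup.
One says that $(G,K)$ is a {\it Gelfand pair} if the compactly supported
$K$-bi-invariant measures on $G$ commute under convolution. In this case $G$ is
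unimodular and
\begin{equation}\label{comm}
KxKyK=KyKxK\qquad\mbox{for all } x,y\in G.
\end{equation}
The property is preserved if one factors out a closed normal subgroup, enlarges
$K$, or replaces $G$ by an open subgroup containing $K$. A general reference is
\cite{Wo}.

The Gelfand pairs of connected Lie groups are the commutative homogeneous spaces.
Vinberg \cite{Vin} determined their structure, and Yakimova \cite{Y1}, \cite{Y2}
classified them, starting from the known lists of spherical subgroups and from
Vinberg's list of spaces of Heisenberg type. These works rest on invariant
differential operators, which have no counterpart for general groups. Beyond Lie
groups there are two classical sources of non-amenable examples.

\begin{df}
A closed subgroup $S\subset\Aut X$ is called a {\it building group} in the
following two cases.

a) $X$ is the Bruhat--Tits building of an absolutely simple adjoint algebraic
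group ${\bf G}$ of $k$-rank at least $2$ over a non-archimedean local field $k$,
and $S={\bf G}(k)^+$ is the group generated by the root subgroups.

b) $X$ is a locally finite tree with all degrees at least $3$, and $S$ is doubly
transitive on the ends of $X$.
\end{df}

A building group is cocompact in $\Aut X$ and forms a Gelfand pair with the
stabiliser of a suitable vertex, see \cite{Md}, \cite{Ol}, \cite{BM}. The main
result of this article is that Lie groups and building groups account for all
compactly generated Gelfand pairs.

\vskip1ex\noindent
{\bf Theorem 0.1.} {\it Let $(G,K)$ be a Gelfand pair with $G$ compactly
generated. Then there are building groups $S_i\subset\Aut X_i$, where
$1\le i\le q$ and $q\ge0$, a continuous action of $G$ on
$X=X_1\times\dots\times X_q$, and a closed normal subgroup $S\subset G$ such that

i) $L=G/S$ is a Lie group and $L/L^0$ is virtually abelian;

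ii) $S$ acts on $X$ properly, and its image in $\Aut X$ contains
$S_1\times\dots\times S_q$ as a cocompact normal subgroup;

iii) the homomorphism $G\to L\times\Aut X$ has compact kernel and closed
cocompact image.}
\vskip1ex

If $K_L$ is the image of $K$ in $L$, then $L^0K_L/K_L$ is a commutative
homogeneous space, so \cite{Y1} and \cite{Y2} apply to it. For
$G={\rm GL}_n(\mathbb Q_p)$ one can take $S=\{|\det|=1\}$ and $L=\Z$. Compact
generation cannot be omitted, as the pair
$(\mathbb Q_p\rtimes\Z_p^\times,\Z_p^\times)$ shows, but any $G$ is a directed
union of open subgroups covered by the theorem. The theorem determines $G$ up to a
compact kernel and a cocompact embedding. We do not list all admissible
subgroups $K$ of a given $G$, and we do not classify the building groups of
type~b).

Here are two consequences. The graphs in the first one are the discrete analogues
of Selberg's weakly symmetric spaces.

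\vskip1ex\noindent
{\bf Theorem 0.2.} {\it If in addition $G$ is totally disconnected, then it acts
properly and cocompactly by isometries on $\rl^n\times X$ for some $n$. In
particular, a connected locally finite graph in which any two vertices can be
interchanged by an automorphism is quasi-isometric to the product of a Euclidean
space and a Euclidean building.}

\vskip1ex\noindent
{\bf Theorem 0.3.} {\it A non-compact, compactly generated, topologically simple
locally compact group occurs in a Gelfand pair if and only if it is a connected
Lie group or a building group.}
\vskip1ex

Earlier classification results beyond Lie groups assume some geometry in advance.
Macpherson \cite{Mp} proved that infinite locally finite distance-transitive
graphs are tree-like. For groups acting on a building, commutativity was related
to the Euclidean type and to strong transitivity in \cite{Le}, \cite{APV} and
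\cite{CC}. The closest work is that of Monod \cite{Mo}. He showed that every
Gelfand pair has a decomposition $G=KP$ with $P$ amenable. Combining this with
\cite{CM}, he classified the Gelfand pairs acting properly and cocompactly on a
geodesically complete ${\rm CAT}(0)$ space. Recent analytic results on general
Gelfand pairs can be found in \cite{CW} and \cite{Mo2}. Monod's decomposition is
used below. Our task is to produce the geometry from commutativity alone.

Most of the proof concerns totally disconnected groups. Commutativity enters
through two new facts. In section 1 we show that $G=KP_a$ for the dynamical
parabolic subgroup $P_a$ of {\it every} element $a$. In section 2 we show that a
non-compact $G$ contains an undistorted element, and deduce that amenable pairs
are virtually abelian modulo a compact normal subgroup. Sections 3 and 4 imitate
the Borel--Tits theory and turn the Furstenberg boundary of $G$ into a spherical
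building. In section 5 this building is recognised as the boundary of a Euclidean
one. The passage through a topological building at infinity goes back to Burns and
Spatzier \cite{BS}. The three theorems are proved in section 6.

\vskip1ex
The following notation is used throughout.

``Bounded'' means relatively compact, and $G^0$ is the identity component of $G$.

For closed subgroups, $Q\preceq Q'$ means that $Q\cap Q'$ has finite index in $Q$.

$\md_Q(g)$ is the factor by which $x\mapsto gxg^{-1}$ multiplies the Haar measure
of $Q$.

$P_a=\{x: (a^nxa^{-n})_{n\ge0}\mbox{ is bounded}\}$, \
$M_a=P_a\cap P_{a^{-1}}$, \ $N_a=\{x: a^nxa^{-n}\to 1\}$.

\noindent
For a compact open subgroup $U$ and a given $a$, set
$$
U_\pm=\bigcap_{n\ge0}a^{\pm n}Ua^{\mp n},\quad U_0=U_+\cap U_-,\quad
U_{++}=\bigcup_{n\in\Z}a^nU_+a^{-n},\quad U_{--}=\bigcup_{n\in\Z}a^nU_-a^{-n}.
$$
We rely on the structure theory of Willis and Baumgartner--Willis. It holds for
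automorphisms as well as for elements.

\begin{prop}\label{wil} {\rm \cite{W1}, \cite{W2}, \cite{W4}, \cite{BW}}
Let $a$ be an element of a second countable totally disconnected locally compact
group.

1) Let $s(a)$ be the minimum of $[aUa^{-1}:U\cap aUa^{-1}]$ over all compact open
subgroups $U$, and call the minimising subgroups {\rm tidy}. If $U$ is tidy, then
$U=U_+U_-$, $U_-=U\cap P_a$, $U_+=U\cap P_{a^{-1}}$, the groups $U_{++}$ and
$U_{--}$ are closed, and $U_{--}=N_aU_0$. Such a $U$ is tidy for all powers of
$a$. Finite intersections of tidy subgroups are tidy.

2) $P_a$ is closed, $N_a$ is normal in it, and $P_a=N_aM_a$. The group
$\nub(a)=\overline{N_a}\cap M_a$ is the intersection of all tidy subgroups, and it
has no proper open $a$-invariant subgroup.

3) If $Q$ is a closed subgroup normalised by $a$ and $a^nxa^{-n}Q\to Q$, then
$x\in N_aQ$.
\end{prop}

\head{1. Parabolic subgroups}

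In sections 1--5, $(G,K)$ is a Gelfand pair in which $G$ is second countable,
totally disconnected and compactly generated, and $K$ is open. Fix a compact
generating set $\Sigma=\Sigma^{-1}=K\Sigma K$ containing $K$, and set
$d=|\Sigma/K|$. Two points $u,v\in G/K$ are {\it neighbours} if
$u^{-1}v\subset\Sigma$.

The following remarks will be used without reference. An open subgroup normalised
by $a$ contains $N_a$. Hence so does every open subgroup of finite index. If $U$
is tidy, then $U_0$ is open in $M_a$ and normalised by $a$. Hence the
$\langle a\rangle$-conjugates of a bounded subset of $M_a$ form a bounded set. If
$M'\subset M_a$ is open of finite index, then it contains $\nub(a)$, so
$N_aM'=\overline{N_a}M'$ is open of finite index in $P_a$. Finally,
$\md_{P_a}(a)=s(a^{-1})^{-1}$, and $s(a^{-1})=s(a)$ because $G$ is unimodular.

\begin{df}
Elements $a,b\in G$ are {\it twins} if the set $\{b^na^{-n}:n\in\Z\}$ is bounded.
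\end{df}

This is an equivalence relation. If $V$ is a compact subgroup normalised by $a$,
then all elements of $Va$ are twins of $a$. So are the conjugates of $a$ under
$M_a$. Twins define the same groups $P$, $M$ and $N$. A continuous real character
of a closed subgroup containing two twins takes equal values on them. In
particular, twins have the same value of $s$.

The first lemma is essentially contained in \cite[Section 4]{CRW}.

\begin{lm}\label{conj}
If $U$ is tidy for $a$, then every $b\in UaU$ is $U$-conjugate to an element of
$U_0a$.
\end{lm}

\begin{proof}
Draw an arrow from $gU$ to $g'U$ when $g^{-1}g'\in UaU$. We have $UaU=U_-aU$, and
$U_-$ fixes all points $a^{-n}U$ with $n\ge0$. By induction, every finite directed
path is a translate of a segment of the line $(a^nU)$. Since $U$ is compact, there
is $r\in U$ with $b^nU=ra^nU$ for all $n\in\Z$. Then $r^{-1}bra^{-1}$ fixes every
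$a^nU$, so it lies in $U_0$.
\end{proof}

\begin{lm}\label{fix}
Let $U$ be tidy for $a$.

1) In a compact homogeneous space of $G$, the fixed points of $N_a$ form finitely
many $U_0$-orbits.

2) Let $Q\ni a$ be a closed subgroup. If $Q/(Q\cap P_a)$ has an invariant
probability measure, then $Q\preceq P_a$.
\end{lm}

\begin{proof}
1) The group $U$ has a finite number $k$ of orbits. If $N_a$ fixes $y$, then
$Uy=U_+y$, because $U_-\subset U_0N_a$. Take $k+1$ fixed points $y_i$. For every
$n$, two of the points $a^ny_i$ lie in one $U_+$-orbit. Thus two of the $y_i$ lie
in one orbit of $a^{-n}U_+a^n$ for infinitely many $n$. These compact groups
decrease to $U_0$.

2) We may work inside $Q$. Let $y$ be the base point. The open sets
$a^{-n}Uy=a^{-n}U_+a^ny$ have the same positive measure and decrease to $\{y\}$.
So the measure has an atom, and the space is finite.
\end{proof}

\begin{thm}\label{par}
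$G=KP_a$ for every $a\in G$.
\end{thm}

\begin{proof}
Let $U$ be tidy for $a$. All limits in this proof are taken along a fixed free
ultrafilter on $\mathbb N$. For a bounded set $E$, let $Q(E)$ be the set of limits
of bounded sequences $(x_n)$ such that $a^nx_na^{-n}\in E$ for almost all $n$. The
union $Q$ of all $Q(E)$ is a subgroup containing $P_a$. By (\ref{comm}) we have
$xa^{-n}\in Ka^{-n}KxK$. So for any $x$ and $n$ there is $k\in K$ with
\begin{equation}\label{move}
a^nkxa^{-n}\in KxK.
\end{equation}
Hence $G=KQ$, and it suffices to prove that $Q\subset KP_a$.

First, {\it each $Q(E)$ lies in finitely many cosets $gU_{--}$.} Indeed, if
$a^nx_na^{-n}\in U$, then $x_n\in(a^{-n}U_+a^n)U_{--}$. The first factor has its
limit in $U_0$, and $U_{--}$ is closed. So $Q(U)\subset U_{--}$. Now cover $E$ by
finitely many cosets $gU$, and note that $Q(gU)^{-1}Q(gU)\subset Q(U)$.

Second, {\it $K\cap Q$ lies in finitely many cosets $U_-g$.} It is enough to check
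that $U\cap Q\subset U_-$. Let $x_n=x_n^+x_n^-$ with $x_n^\pm\in U_\pm$, and
suppose $a^nx_na^{-n}$ is bounded. Then $a^nx_n^+a^{-n}$ is bounded in the closed
group $U_{++}$, so it stays in $a^jU_+a^{-j}$ for some $j$. Hence
$\lim x_n^+\in U_0$, as required.

Let $x\in Q$ and $m\ge0$. Apply (\ref{move}) with the exponent $m+n$ and take the
limit over $n$. This gives $k_m\in K$ with $a^mk_mxa^{-m}\in Q(KxK)$. Since
$a,x\in Q$, we have $k_m\in K\cap Q$. By the two finiteness statements, there are
$m$ and $j>0$ such that
$$
k_{m+j}\in U_-k_m,\qquad a^{m+j}k_{m+j}xa^{-m-j}\in a^mk_mxa^{-m}U_{--}.
$$
For $y=k_mx$ this yields $a^jya^{-j}\in VyV$, where $V=a^{-l}U_-a^l$ and $l$ is
large. As $aVa^{-1}\subset V$, conjugation by $a^j$ maps the compact set $VyV$
into itself. Thus $y\in P_a$.
\end{proof}

\head{2. Amenable pairs}

Theorem \ref{par} says nothing if all cyclic subgroups of $G$ are bounded. We
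exclude this case first. Let $\mathcal A$ be the set of non-empty compact
$K$-bi-invariant subsets of $G$. By (\ref{comm}) it is a commutative monoid with
unit $K$. The next proof adapts Berkovich's construction of a multiplicative
seminorm \cite[Theorem 1.2.1]{Be}.

\begin{lm}\label{trop}
If $G$ is not compact, there is a function $\omega:\mathcal A\to\rl$ such that
$$
\omega(\Sigma)=1,\qquad \omega(E\cup F)=\max(\omega(E),\omega(F)),\qquad
\omega(EF)=\omega(E)+\omega(F).
$$
\end{lm}

\begin{proof}
Let $\Omega$ be the set of functions that satisfy the rule for unions together
with
$$
\omega(K)=0,\qquad \omega(E\Sigma)=\omega(E)+1,\qquad
\omega(EF)\le\omega(E)+\omega(F).
$$
Let $|E|$ be the least $n\ge0$ with $E\subset\Sigma^n$, where $\Sigma^0=K$. Then
$|\Sigma^n|=n$. The sequence $|E\Sigma^n|-n$ is non-increasing and at least
$-|E|$, and its limit defines an element of $\Omega$. Every $\omega\in\Omega$
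satisfies $|\omega(E)|\le|E|$. By Zorn's lemma $\Omega$ has a minimal element
$\omega$.

The function $\lim\omega(E^n)/n$ belongs to $\Omega$. Here we use the identities
$(EF)^n=E^nF^n$ and $(E\cup F)^n=\bigcup E^iF^{n-i}$. By minimality,
$\omega(E^n)=n\omega(E)$. Now fix $F$. The sequence $\omega(EF^n)-n\omega(F)$ is
non-increasing and at least $-\omega(E^{-1})$. Its limit, as a function of $E$,
again belongs to $\Omega$. So the sequence is constant.
\end{proof}

An element $a$ is {\it undistorted} if the word length of $a^n$ grows linearly.
The counting below is modelled on the monotonicity of intersection numbers in a
distance-regular graph, cf. \cite{Iv}.

\begin{lm}\label{und}
If $G$ is not compact, then it contains an undistorted element.
\end{lm}

\begin{proof}
For $u,v\in G/K$ set $\omega(u,v)=\omega(u^{-1}v)$. This function is
$G$-invariant, satisfies the triangle inequality, and is at most $1$ on
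neighbours. Call a path $\gamma=(u_0,\dots,u_l)$, $l\ge1$, {\it straight} if
$\omega(u_0,u_l)=l$. Straight paths exist, they are geodesics, and their subpaths
are straight.

Let $D^-(\gamma)$ be the set of points that can be added at the beginning of
$\gamma$ so that it stays straight. Define $D^+(\gamma)$ in the same way at the
end. Let $\varphi$ be the characteristic function of the union of the double
cosets on which $\omega=l+1$. If $K$ has volume $1$, then $|D^-(\gamma)|$ and
$|D^+(\gamma)|$ are the values of $1_\Sigma*\varphi$ and $\varphi*1_\Sigma$ on
$u_0^{-1}u_l$. By commutativity they are equal. Denote this number by $e(\gamma)$.
A straight extension at the end can only shrink $D^-$, and one at the beginning
can only shrink $D^+$. So $e$ does not increase under straight extensions on
either side.

Choose $\gamma$ with $e(\gamma)$ minimal. We claim that if the concatenations
$\alpha\gamma$ and $\gamma\beta$ are straight, then so is $\alpha\gamma\beta$.
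Let $\alpha$ consist of a point $u$ followed by $\alpha'$. By induction
$\alpha'\gamma\beta$ is straight. The inclusion
$D^-(\alpha'\gamma\beta)\subset D^-(\alpha'\gamma)$ is an equality, since both
sets have $e(\gamma)$ elements. The second set contains $u$, and the claim
follows.

Set $E=u_0^{-1}u_l$. Since $\omega(E^2)=2l$, there is a point $v$ with
$u_l^{-1}v=E$ and $\omega(u_0,v)=2l$. Take $a\in G$ with $au_0=u_l$ and $au_l=v$.
The path $\gamma\cdot a\gamma$ is straight. By the claim, so is
$\gamma\cdot a\gamma\cdots a^n\gamma$ for every $n$.
\end{proof}

\begin{lm}\label{cg}
Let $H$ be a compactly generated closed subgroup of $G$ such that $H\preceq M_a$
for all $a\in H$. Let $R\subset H$ be an open normal subgroup with $H/R$ virtually
abelian. Then $R$ is compactly generated and quasi-isometrically embedded in $H$.
\end{lm}

\begin{proof}
The conclusion is transitive and is not affected by passing to open subgroups of
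finite index. So we may assume that $H=R\rtimes\langle a\rangle$ and
$H\subset M_a$. Then $H$ is generated by $a$ and a bounded set $E\subset R$
normalised by $a$. A word in $a$ and $E$ representing an element of $R$ can be
rewritten as a word in $E$ that is not longer.
\end{proof}

\begin{thm}\label{amen}
If $G$ is amenable, then it has a compact open normal subgroup with virtually
abelian quotient.
\end{thm}

\begin{proof}
By Theorem \ref{par} and Lemma \ref{fix}, every $M_a$ has finite index in $G$.

Let $\bar G$ be a discrete quotient of $G$ with a normal subgroup $\Z^r$ of finite
index. For a generic $b\in\Z^r$, the subgroup $P_b\subset\bar G$ is the
centraliser of $\Z^r$, so $\dim{\rm Hom}(P_b,\rl)=r$. By Theorem \ref{par}, $P_b$
is generated by a finite subgroup and $d$ elements. Hence $r\le d$. Choose such a
quotient $G/R$ with $r$ maximal, and assume that $R$ is not compact. By Lemma
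\ref{cg}, and Lemma \ref{und} applied to $(RK,K)$, there is $a\in R$ that is
undistorted in $G$.

Choose a compact open subgroup $V\subset M_a$ and a compact symmetric
$V$-bi-invariant generating set of $M_a$, both normalised by $a$. They make
$M_a/V$ a locally finite graph with a base point $o$. The map $\theta(xV)=xaV$ is
an automorphism of this graph commuting with $M_a$, and
$t=\lim{\rm dist}(o,\theta^no)/n$ is positive. The function
$$
f(y)=\inf_{n\in\Z}\bigl({\rm dist}(y,\theta^no)+nt\bigr)
$$
is finite, $1$-Lipschitz, and satisfies $f\circ\theta=f+t$. All such functions,
taken modulo constants, form a compact convex $M_a$-space. By amenability one of
them satisfies $f(xy)=f(y)+\chi(x)$. Here $\chi:M_a\to\rl$ is a homomorphism with
$\chi(V)=0$ and $\chi(a)=t$. Let $R'$ be the intersection of $R$ with the finitely
many conjugates of $\ker\chi$. Then $G/R'$ is discrete and virtually abelian, and
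$R/R'$ is infinite. This contradicts the choice of $r$.
\end{proof}

\head{3. Tori}

\begin{df}
A subgroup $A\subset G$ is called a {\it torus} if it has a compact normal
subgroup $A_0$ such that $A/A_0$ is a finitely generated abelian group.
\end{df}

Tori are flat in the sense of Willis. We use this in the following form.

\begin{prop}\label{flat} {\rm \cite[Section 4]{SW}, \cite{W3}}
Let $A$ be a torus. There is a compact open subgroup that is tidy for all elements
of $A$. There are finitely many homomorphisms $\rho:A\to\rl$ with infinite cyclic
images, called {\rm roots}, such that
$$
\log s(b)=\sum_\rho\max(\rho(b),0)\qquad(b\in A).
$$
For each root there is a closed subgroup $G_\rho$, normalised by $A$, such that
$\md_{G_\rho}(b)=e^{\rho(b)}$, and $G_\rho\subset P_b$ whenever $\rho(b)\le0$.
\end{prop}

Let $\gt a$ be the quotient of $(A/A_0)\otimes\rl$ by the common kernel of the
roots. Its dimension is the {\it rank} of $A$. The function $\log s$ extends to a
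norm on $\gt a$. The {\it walls} $\ker\rho$ form the set where this norm is not
locally linear. They divide $\gt a$ into relatively open rational cones, the
{\it faces}. Faces of codimension $0$ and $1$ are {\it chambers} and {\it facets}.
We say that $b\in A$ lies in a subset of $\gt a$ if its image does. Set
$$
M=\bigcap_{b\in A}M_b.
$$
This closed subgroup contains $A$. Since $M_b\cap M_c\subset M_{bc}$ for
$b,c\in A$, it suffices to intersect over finitely many elements generating
$A/A_0$.

\begin{lm}\label{face}
Let $b,c\in A$. If $c$ lies in the closure of the face of $b$, then
$P_b\preceq P_c$ and $N_b\subset P_c$. If $c$ lies in the linear span of this
face, then $M_b\preceq M_c$.
\end{lm}

\begin{proof}
Let $U$ be tidy for $A$, and write $U^g=g^{-1}Ug$. Suppose $c$ is in the closure.
For some $j>0$ the element $b^jc^{-1}$ lies in the face of $b$. Then for $n\ge0$
$$
[U:U\cap U^{c^n}\cap U^{b^{jn}}]\le s(c^n)\,s(b^{jn}c^{-n})=s(b^{jn})
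=[U:U\cap U^{b^{jn}}].
$$
So $U\cap U^{b^{jn}}\subset U^{c^n}$, and $U\cap P_b\subset P_c$. Thus
$P_b\cap P_c$ is open in $P_b$. It contains $b$ and therefore $N_b$. The
$P_b$-orbit of the base point in the compact space $G/P_c$ is now fixed pointwise
by $N_b$, and its stabilisers are open in $P_b$. By Lemma \ref{fix} this orbit is
finite. The same holds for $b^{-1}$ and $c^{-1}$, so $M_b\preceq M_c$. Finally, an
element in the span of the face is a quotient of two elements in the face.
\end{proof}

\begin{lm}\label{rank}
The ranks of the tori of $G$ are bounded.
\end{lm}

\begin{proof}
We use the Furstenberg entropy. By Theorem \ref{par}, $G/P_b$ has a unique
$K$-invariant probability measure $\nu_b$. The density $f^b_g$ of $g\nu_b$ with
respect to $\nu_b$ is locally constant. For $g\in P_b$ its value at the base point
is $\md_{P_b}(g)$. Set
$$
h(b)=-\int\sum_{gK\subset\Sigma}\log f^b_g\,d\nu_b .
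$$
The integrand is $K$-invariant, hence constant. The representatives $g$ can be
taken in $P_b$, and then $\md_{P_b}(g)$ is a ratio of two positive integers not
exceeding $d$. So $h$ takes only finitely many values on $G$.

Let $b,c\in A$, with $c$ in the closure of the face of $b$. Set $Q=P_b\cap P_c$.
Lift $\nu_b$ evenly to the finite cover $G/Q$. The lift is $K$-invariant, so it
projects to $\nu_c$, and $f_g^c$ is a conditional expectation of $f_g^b$. By
Jensen's inequality $h(b)\ge h(c)$.

Suppose that equality holds. Then $f^b_g=f^c_g$ on $G/Q$ for $g\in\Sigma$, and by
the cocycle identity for all $g$. Hence $\md_Q=\md_{P_c}$ on $Q$, and the compact
space $P_c/Q$ has an invariant measure. Lemma \ref{fix} gives $P_c\preceq P_b$. If
$\rho(c)=0$, we get $G_\rho\preceq P_b$. Then $b$ maps a compact open subgroup of
$G_\rho$ into itself, so $\rho(b)\le0$.

It follows that $h(b)+h(b^{-1})>h(c)+h(c^{-1})$ unless $b$ and $c$ lie in the same
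face. This bounds the length of a chain of faces.
\end{proof}

\begin{lm}\label{ext}
Let $m\in M$. There are a torus $A'\subset M$ containing $m$ and a linear
isometric embedding $\gt a\to\gt a'$ such that every $b\in A$ has a positive power
with a twin in $A'$ having the same image in $\gt a'$.
\end{lm}

\begin{proof}
Let $a_1,\dots,a_k$ generate $A$ modulo $A_0$. The product $D$ of the groups
$\nub(a_i)\cap M$ is a compact normal subgroup of $M$. Let $V\subset M$ be the
preimage of a subgroup of $M/D$ tidy for $m$. Then $V$ is tidy for $m$ in $M$. Set
$V_0=V\cap M_m$.

By Proposition \ref{wil}, $V$ contains an open subgroup normalised by $a_i$.
Conjugation by $a_i$ has finite orbits on the cosets of this subgroup in $M$.
Replacing the $a_i$ by powers, we may therefore assume that they normalise $V$ and
$VmV$. Modulo $V$ they generate a finite-by-abelian group. After taking further
powers they commute modulo $V$.

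By Lemma \ref{conj} there are $a_i'\in Va_i$ such that
$a_i'ma_i'^{-1}\in V_0m$. These elements normalise $V$ and $M_m$, hence $V_0$, and
they commute with $m$ modulo $V_0$. So they lie in $M_m$, and their commutators lie
in $V\cap M_m=V_0$. Thus $V_0$, $m$ and the $a_i'$ generate a torus $A'$. The
elements $\prod a_i^{n_i}$ and $\prod a_i'^{\,n_i}$ are twins. In particular,
$\gt a$ and $\gt a'$ induce the same seminorm on $\rl^k$.
\end{proof}

From now on $A$ is a torus of maximal rank. Then $\gt a'=\gt a$ in Lemma
\ref{ext}, with the same faces. So any given $m\in M$ can be assigned a point of
$\gt a$ in such a way that {\it Lemma \ref{face} holds with $c=m$}. If $a\in A$
lies in a chamber, then $M$ has finite index in $M_a$. Therefore
\begin{equation}\label{uni}
M\preceq M_m\qquad\mbox{for all } m\in M.
\end{equation}
In particular, every element of $M$ normalises a compact open subgroup of $M$, and
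all closed subgroups of $M$ are unimodular.

\head{4. The spherical building}

Let $B$ be the Furstenberg boundary of $G$. By \cite{Mo}, $K$ is transitive on $B$
and the stabilisers $G_z$ are amenable. The action of $G$ on $B$ is strongly
proximal, and this property passes to any closed cocompact subgroup $Q$. It means
that every non-empty closed $Q$-invariant set of probability measures contains a
point mass. In particular, any two non-empty closed $Q$-invariant subsets of $B$
meet. Denote by $B(b)$ the set of fixed points of $N_b$.

\begin{lm}\label{min}
For every $b\in G$ the set $B(b)$ is non-empty, and each open subgroup
$M'\subset M_b$ of finite index is transitive on it. If $P_b\preceq P_c$, then
$B(b)\subset B(c)$.
\end{lm}

\begin{proof}
The group $\overline{N_b}\subset U_{--}$ is amenable. Its invariant probability
measures form a closed $P_b$-invariant set, so $B(b)\ne\emptyset$. By Lemma
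\ref{fix} the $M'$-orbits in $B(b)$ are compact. They are invariant under the
cocompact group $N_bM'$, so there is only one. For the last claim, $B(b)$ and
$B(c)$ are invariant under $P_b\cap P_c$, which is cocompact and transitive on
$B(b)$.
\end{proof}

Let $a\in A$ lie in a chamber $C$. The group $M$ is transitive on $B(a)$, and both
$M$ and the stabilisers are unimodular. So $B(a)$ carries an $N_aM$-invariant
probability measure, and it must be a single point. This point $z_C$ depends only
on $C$. It is fixed by $P_a$. Since $G_{z_C}$ is amenable, Lemma \ref{fix} shows
that {\it $P_a$ has finite index in $G_{z_C}$.} Let $F$ be the finite set of all
points $z_C$. It is fixed pointwise by $M$.

\begin{lm}\label{per}
Let $a\in A$ lie in a chamber, and let $a'$ be a twin of a positive power of $a$.
Then all fixed points of $a'$ in $B$ belong to $F$. Every element of $G$ that
commensurates $M$ preserves $F$.
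\end{lm}

\begin{proof}
Let $a'z=z$. There is a conjugate $c$ of $a$ with $B(c)=\{z\}$. Replacing $a'$ by
a power, we may assume that $a'\in P_c=N_cM_c$. The sequence $c^na'c^{-n}$ has a
limit point $m\in M_c$. By Lemma \ref{conj}, applied in $P_c$, some
$P_c$-conjugate of $a'$ is a twin of $m$. After conjugating $c$ and $m$ in $P_c$,
we may assume that $a'$ itself is a twin of $m$. Then $M_m=M_a$, and
$M_c\preceq M_m$ by a conjugate of (\ref{uni}). So a power of $c$ lies in $M$. By
Lemma \ref{face}, $P_b\preceq P_c$ for $b$ in some chamber $C$, and hence $z=z_C$.

It follows that $F$ is exactly the set of points with finite $M$-orbit. This
proves the second claim.
\end{proof}

\begin{lm}\label{bru}
Let $a\in A$ lie in a chamber. For every $y\in B$ the sequence $a^ny$ converges to
a point of $F$. The space $B$ is the disjoint union of the {\rm cells} $N_az$,
$z\in F$.
\end{lm}

\begin{proof}
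Let $x$ be a limit point of $a^ny$, and let $U$ be tidy for $a$. The sequence
visits $Ux$ twice, so $x$ is fixed by an element of $Ua^jU$ with $j>0$. By Lemmas
\ref{conj} and \ref{per}, $Ux$ meets $F$. Apply this to the tidy subgroups
$\bigcap_{|i|\le k}a^iUa^{-i}$, which decrease to $U_0$. We find that $U_0x$ meets
$F$. Since $U_0\subset M_a$ preserves $F$, we have $x\in F$. So all limit points
lie in a finite set of fixed points of $a$, and the sequence converges to one of
them, say $z$. Then $y\in N_az$ by Proposition \ref{wil}.
\end{proof}

Let $\cN$ and $T$ be the setwise and the pointwise stabiliser of $F$. We have
$M\subset T\subset G_{z_C}\cap G_{z_{-C}}$, and the last group contains $M_a$ with
finite index. So $M$ has finite index in $T$ and in $\cN$.

Define a homomorphism $\delta:T\to\rl^F$ by $\delta_z(t)=-\log\md_{G_z}(t)$. It is
$\cN$-equivariant. If $b\in A$ lies in $C$, then $\delta_{z_C}(b)=\log s(b)$. So on
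$A$ the function $\delta_{z_C}$ is the sum of the roots that are positive on $C$.
It follows that the points $z_C$ are distinct, that $\delta$ identifies $\gt a$
with a subspace of $\rl^F$, and that
\begin{equation}\label{ch}
\overline C=\{v\in\gt a:\ v_{z_C}\ge v_z\mbox{ for all }z\in F\}.
\end{equation}
The same computation applies to the tori $A'$ of Lemma \ref{ext}. Hence
$\delta(M)\subset\gt a$, and $\gt a$ is the span of $\delta(T)$. Thus the finite
group $\cN/T$ acts faithfully on the Euclidean space $\gt a\subset\rl^F$ by
isometries. It permutes the chambers in the same way as the points of $F$.

Let $C$, $C'$ be adjacent chambers, separated by a wall $\Pi$. Let $a,a',c\in A$
lie in $C$, in $C'$ and in the facet between them, respectively. Set
$$
z=z_C,\quad z'=z_{C'},\quad Y=B(c),\quad H=\bigcap_{b\in\Pi}M_b,\quad
R^\pm=N_{a^{\pm1}}\cap H.
$$
The group $H$ contains $M$, and by Lemma \ref{face} it has finite index in $M_c$.

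\begin{lm}\label{wall}
1) The set $Y$ is infinite and contains $z$, $z'$. If $b\in A$ lies strictly on the
same side of $\Pi$ as $C$, then $H\cap P_b=H\cap P_a$, and $N_b\cap H$ fixes $z$
and is transitive on $Y\setminus\{z\}$. The same holds for $C'$, $a'$, $z'$.

2) $H_z\cap H_{z'}=H\cap T$. The group $\langle R^+,R^-\rangle$ is doubly
transitive on $Y$, and it contains an element $n\in\cN$ acting on $\gt a$ as the
reflection in $\Pi$.

3) $N_b\cap P_c\subset\overline{N_c}\,(N_b\cap H)$ for all $b\in A$.
\end{lm}

\begin{proof}
1) By Lemmas \ref{face} and \ref{min}, $Y$ contains $z$ and $z'$, and all open
subgroups of finite index in $H$ are transitive on it. So $Y$ is infinite. If
$h\in H$ and $hz\in F$, then $h^{-1}ch$ is a twin of $c$ fixing $z$. Hence
$\delta_{hz}(c)=\delta_z(c)$, and (\ref{ch}) shows that $Y\cap F=\{z,z'\}$. By
Lemma \ref{bru} and Proposition \ref{wil}, applied in $H$, we get
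$Y=\{z\}\cup R^+z'$.

There are $i,j>0$ and $e\in\Pi$ with $b^j=ea^i$. Since $H\subset M_e$, we have
$H\cap P_{b^{\pm1}}=H\cap P_{a^{\pm1}}$. Likewise
$H\cap P_{a'}=H\cap P_{a^{-1}}$. So $H\cap M_b=H\cap M_a$ fixes $z'$, and
$(N_b\cap H)z'=(H\cap P_b)z'=(H\cap P_a)z'=R^+z'$.

2) The group $H_z\cap H_{z'}$ contains $H\cap P_a\cap P_{a'}=H\cap M_a$ with finite
index. Hence an element $h\in H$ preserving $\{z,z'\}$ commensurates $M$, and
$h\in\cN$. For $b\in\Pi$ the element $hbh^{-1}$ is a twin of $b$. So $h$ fixes
$\Pi$ pointwise. It is the identity of $\gt a$ if it fixes $z$, and the reflection
if it interchanges $z$ and $z'$. Double transitivity follows from 1).

3) The group $\overline{N_c}H$ is open in $P_c$ and contains $b$, so it contains
$N_b\cap P_c$. Now apply the third part of Proposition \ref{wil} to
$\overline{N_c}H/\overline{N_c}\cong H/(H\cap\overline{N_c})$.
\end{proof}

Let $W\subset\cN/T$ be generated by the reflections in the walls, and let $\cN^+$
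be its preimage in $\cN$. The set of walls is $W$-invariant. By
\cite[Ch.~V, \S3]{Bo}, $W$ is simply transitive on the chambers and is generated
by the reflections in the facets of any one of them. Let $G^\dagger$ be the normal
subgroup generated by all $N_b$, $b\in G$, and set $G^+=G^\dagger T$.

\begin{thm}\label{tits}
The subgroup $G^+$ is open of finite index in $G$. If $a\in A$ lies in a chamber
$C$, then $P=N_aT$ is the stabiliser of $z_C$ in $G^+$, and $(P,\cN^+)$ is a Tits
system in $G^+$ with Weyl group $W$. Its building $\Delta$ has the set of chambers
$B$ and the apartment $F$. The panels meeting $F$ are the sets $B(c)$ with $c$ in
a facet. The whole group $G$ acts on $\Delta$ by automorphisms.
\end{thm}

\begin{proof}
Let $z=z_C$. The group $N_aM$ contains an open normal subgroup of finite index of
$G_z$. This subgroup contains $N_a$, so its orbits are the cells. Hence $G_z$
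permutes the cells. Let $P$ be the kernel of this action. It is open in $G_z$,
contains $N_a$, and $P\cap\cN=T$. Since $P$ preserves the cell of $z_{-C}$ and
$G_z\cap G_{z_{-C}}\subset\cN$, we have $P=N_aT$.

Take a facet of $C$ and use the notation of Lemma \ref{wall}. The group $R^+$ moves
$z'$, so $nPn^{-1}\not\subset P$. The only other axiom to be checked is
$$
nPw\subset PwP\cup PnwP\qquad(w\in\cN^+).
$$
The group $\overline{N_c}$ lies in $P$ and is normalised by $n$, and
$P=\overline{N_c}R^+T$ by Lemma \ref{wall}. So it suffices to consider $nxw$ with
$x\in R^+$. The group $wPw^{-1}$ is open in $G_{wz}$ and contains $a$. By Lemma
\ref{wall} it contains $R^+$ if $wC$ is on the same side of $\Pi$ as $C$, and $R^-$
otherwise. In the first case $nxw\in nwP$. The same is true if $x$ fixes $z'$, for
then $x\in T$. In the remaining case $x^{-1}z'=x'z$ with $x'\in R^-$. Then
$nxx'\in H_z=R^+(H\cap T)\subset P$, and $nxw\in Px'^{-1}w\subset PwP$.

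Thus $P\cN^+P$ is a group with a Tits system. By Lemma \ref{bru} it is transitive
on $B$ with stabiliser $P$. So it has finite index in $G$. It is
$\sigma$-compact, hence open, and therefore it contains $G^\dagger$. Since
$n\in G^\dagger$, it equals $G^+$. The panels through $z$ are the sets
$\{z\}\cup Pz'=Y$.

The group $G^\dagger$ is transitive on $B$ and contains $N_a$. So it has the same
orbits on $B\times B$ as $G^+$. For $w\notin T$, the set $P\cup PwP$ is a subgroup
exactly when $w$ represents a simple reflection. Hence the adjacency relations of
$\Delta$ are those non-diagonal $G^\dagger$-orbits whose union with the diagonal is
an equivalence relation. This description does not depend on $C$ and is invariant
under $G$.
\end{proof}

\head{5. The Euclidean building}

Let $\Delta_1,\dots,\Delta_q$ be the irreducible components of $\Delta$, and
$B=B_1\times\dots\times B_q$ the corresponding decomposition. We keep $C$, $a$ and
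$z=z_C$ fixed. Since the panels are compact, every parabolic subgroup of $G^+$
containing $P$ is the product of a compact set and $P$, so it is closed. Hence the
vertices of each type form a compact totally disconnected space, and the chambers
form a closed subset in the product of these spaces. In other words, each
$\Delta_i$ is an infinite compact totally disconnected building.

\begin{lm}\label{split}
For each $i$ there is a normal subgroup $G_i$ of $G^+$, contained in $G^\dagger$,
that is transitive on $B_i$ and trivial on $B_j$ for $j\ne i$. If $\Delta_i$ has
rank one, then $G_i$ is doubly transitive on $B_i$.
\end{lm}

\begin{proof}
Take $e\in A$ in $\overline C$ such that the walls of $C$ containing $e$ are
exactly those of the components $\Delta_j$, $j\ne i$. The set $B(e)$ contains $z$.
It is invariant under $N_a$ and under the groups $H$ of these walls. So it contains
the residue of $z$ isomorphic to $\prod_{j\ne i}B_j$, and $N_e$ acts trivially on
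each of these $B_j$. For a panel $Y\ni z$ of a type in $\Delta_i$, the group
$N_e\cap H$ is transitive on $Y\setminus\{z\}$ by Lemma \ref{wall}. Let $G_i$ be
the normal closure of $N_e$ in $G^+$.
\end{proof}

Contraction groups were used in \cite{CM} to obtain the Moufang property for the
boundary of a given Euclidean building. Here no Euclidean building is available
yet.

\begin{lm}\label{mouf}
If $\Delta_i$ has rank at least $2$, then it is a Moufang building, and its root
groups are induced by subgroups of $G^+$.
\end{lm}

\begin{proof}
Let $\Gamma$ be an irreducible residue of rank $2$ meeting $F$. We show first that
for every $b\in A$ the group $N_b\cap T=N_b\cap M$ acts trivially on $\Gamma$.

Let $\bar M$ be the quotient of $M$ by the kernel of its action on $\Gamma$. For a
closed normal subgroup $E\subset\bar M$, let $A(E)$ be the set of $b\in A$ whose
contraction group in $E$ is trivial. Every $b\in A$ normalises a compact open
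subgroup of $E$, so the tidy subgroups of $E$ are the $b$-invariant ones. By
Proposition \ref{wil}, $b\in A(E)$ if and only if the powers of $b$ act on $E$
equicontinuously at $1$. Hence $A(E)$ is a subgroup, and it contains $b$ as soon as
it contains a positive power of $b$. So $A(E)=A$ if $A(E)$ contains all elements in
two facets that span different walls.

The panels of $\Gamma$ meeting $F$ form a cycle. For such a panel $v$, let $E_v$ be
the kernel of the action of $\bar M$ on $v$. If $c$ lies in the facet of $v$, then
its contraction group in $\bar M$ is the image of $N_c\cap M$, so it lies in $E_v$.
Let $v'$, $v''$ be the neighbours of $v$ in the cycle. An automorphism of a thick
spherical building is trivial if it fixes an apartment and all chambers adjacent to
one chamber of it \cite[Theorem 4.1.1]{Ti}. Hence
$E_v\cap E_{v'}=E_v\cap E_{v''}=1$, and $A(E_v)$ contains the elements in the
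facets of $v'$ and $v''$. These facets span different walls because $\Gamma$ is
irreducible. So $A(E_v)=A$, and therefore $c\in A(\bar M)$. This holds for every
$v$. Thus $A(\bar M)=A$, as claimed.

Now take any wall $\Pi$ of $\Delta_i$, one of its sides, and the corresponding
group $R^+\subset N_a$ of Lemma \ref{wall}. Let $c_1$ lie in a facet of a type in
$\Delta_i$, strictly on that side. Denote the objects attached to this facet by
$Y_1$, $H_1$, $z_1$, $z_1'$. By Lemma \ref{wall}, $R^+$ fixes $z_1$, $z_1'$ and lies
in $\overline{N_{c_1}}(N_a\cap H_1)$. Hence
$R^+\subset\overline{N_{c_1}}(N_a\cap T)$. The panel $Y_1$ lies in an irreducible
residue of rank $2$, so $R^+$ acts trivially on $Y_1$. Thus $R^+$ maps into the
root group of the chosen half-apartment of $\Delta_i$. It is transitive on
$Y\setminus\{z\}$, that is, on the apartments containing this half-apartment. The
root group acts freely on them, so it is the image of $R^+$. It remains to recall
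that $G^+$ is transitive on apartments.
\end{proof}

An infinite irreducible compact totally disconnected Moufang building of rank at
least $2$ is, with its topology, the building at infinity of a locally finite
Bruhat--Tits building \cite{GKVW}. The latter belongs to an absolutely simple group
${\bf G}$ over a non-archimedean local field $k$, and all automorphisms of the
building at infinity extend uniquely to it \cite[Ch.~27, 28]{We}. For $\Delta_i$ of
rank at least $2$ we denote this Bruhat--Tits building by $X_i$. The topology of
$\Aut X_i$ is that of uniform convergence on $B_i$. So the stabiliser of $\Delta_i$
in $G$ acts continuously on $X_i$.

\begin{lm}\label{tree}
If $\Delta_i$ has rank one, then its stabiliser in $G$ acts continuously on a
locally finite tree $X_i$ with all degrees at least $3$ and with space of ends
$B_i$.
\end{lm}

\begin{proof}
Use the notation of Lemma \ref{wall} for the wall of $\Delta_i$, and identify $B_i$
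with $Y$. The group $H$ is unimodular. Indeed, it is generated by $R^\pm$ and
$H\cap T$, and $\md_H$ is trivial on $R^\pm$. For $t\in H\cap T$, a power $m$ of
$t\cdot ntn^{-1}$ lies in $M$ and has $\delta(m)\in\Pi$. So $H\preceq M_m$ by Lemma
\ref{face}, and $\md_H(t)=1$. The group $H\cap T$ is unimodular too. Hence the
space $H/(H\cap T)$ of pairs of distinct points of $Y$ has an invariant measure.

Let $U\subset H$ be tidy for $a$, and let $\nu$ be a $U$-invariant probability
measure on $Y$ with full support. The invariant measure has the form
$f\cdot\nu\otimes\nu$, where $f>0$ is constant on the $U$-orbits, which are open.
The Jacobian $J_g$ of $g\in H$ with respect to $\nu$ is locally constant, and
\begin{equation}\label{jac}
f(gy,gy')\,J_g(y)\,J_g(y')=f(y,y').
\end{equation}

The compact open sets $a^kUz'=a^kU_-a^{-k}z'$ decrease to $\{z'\}$ as
$k\to+\infty$ and exhaust $Y\setminus\{z\}$ as $k\to-\infty$. So
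$\langle a\rangle$ has a compact fundamental domain $E$ in $Y\setminus\{z,z'\}$,
and $H$ is cocompact on the space of triples of distinct points. Near $z$ the
function $J_{a^{-1}}$ is a constant less than $1$. Hence $J_{a^{-k}}\to0$ uniformly
on $E\cup\{z\}$. A pair close to the diagonal can be moved to a pair $(z,a^{-k}y)$,
with $y\in E$ and $k$ large, by an element of a fixed compact subset of $H$. By
(\ref{jac}), $f$ tends to infinity at the diagonal.

Fix a compact set of triples, and let $g\in H$ send a triple $(y_1,y_2,y_3)$ of
this set to another one. By (\ref{jac}) the numbers $\log J_g(y_j)$ are bounded
independently of $g$. For any $y$ there is $j$ such that $(y,y_j)$ and $(gy,gy_j)$
both stay outside a fixed neighbourhood of the diagonal. So $\log J_g$ is uniformly
bounded on $Y$. By (\ref{jac}) these elements $g$ and their inverses are
equicontinuous. Thus the closure of $H$ in ${\rm Homeo}(Y)$ is locally compact and
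acts properly on triples.

By Lemma \ref{split}, $G^+$ induces the same group on $B_i$ as the stabiliser of
$Y$ in $G^+$. This stabiliser contains $\overline{N_c}H$ with finite index. So the
closure $\hat G$ of the group induced on $B_i$ by the stabiliser of $\Delta_i$ in
$G$ is also proper and cocompact on triples. By the locally compact version of
Bowditch's theorem \cite{CD}, $\hat G$ is hyperbolic with boundary $B_i$. A
non-elementary hyperbolic group that is transitive on its boundary acts properly
and cocompactly on a symmetric space of rank one or on a locally finite
semi-regular tree \cite[Theorems D and 8.1]{CCMT}. Since $B_i$ is totally
disconnected, we get a tree. Vertices of degree $2$ can be erased.
\end{proof}

Inducing from the stabiliser of one component in each $G$-orbit of components, we
obtain a continuous action of $G$ on the thick Euclidean building
$X=X_1\times\dots\times X_q$. The chambers at infinity of $X$ form the $G$-space
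$B$. This action need not be proper, and we now describe its stabilisers.

Let $G^\flat$ be the open normal subgroup of finite index that preserves the types
of the cells of $X$. Let $G_\tau$ be the stabiliser of a cell $\tau$ in $G^\flat$.
The maximal cells are called {\it alcoves}. An element is called {\it unipotent}
if it lies in a conjugate of $N_a$.

\begin{lm}\label{stab}
Let $\tau$ be a cell of $X$.

1) The unipotent elements of $G_\tau$ generate a group that is transitive on the
alcoves containing $\tau$.

2) $G_\tau$ has a largest compact normal subgroup $D_\tau$. It is open, it contains
all unipotent elements of $G_\tau$, and $G_\tau/D_\tau$ is finitely generated and
virtually abelian.
\end{lm}

\begin{proof}
1) An element of $N_a$ has conjugates close to $1$, so it fixes an alcove
pointwise. Hence it fixes pointwise a sector pointing to $z$. By Theorem
\ref{tits}, $N_a$ is transitive on the apartments of $X$ having $z$ at infinity.
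Let $\sigma_0,\sigma_1,\sigma_2$ be three alcoves with a common face of codimension
one. There are two apartments, containing $\sigma_1$ and $\sigma_2$ respectively,
that meet in a half-apartment containing $\sigma_0$. Some unipotent element maps
the first apartment to the second and fixes a sector of this half-apartment. It
then fixes the whole half-apartment and sends $\sigma_1$ to $\sigma_2$. The claim
follows, because $X$ is thick and the alcoves containing $\tau$ are connected by
galleries of such alcoves.

2) Let $\mathbb E$ be the apartment with boundary $F$, and assume first that
$\tau\subset\mathbb E$. The group $T$ acts on $\mathbb E$ by a discrete group of
translations. Let $T^1$ be the kernel. The retraction of $X$ onto $\mathbb E$
centred at $z$ is $N_a$-invariant and $T$-equivariant. Hence
$$
P\cap G_\tau=N_\tau T^1,\qquad\mbox{where } N_\tau=\overline{N_a}\cap G_\tau .
$$
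The group $\overline{N_a}$ acts transitively on the open set of chambers opposite
to $z$. The stabiliser of $z_{-C}$ is compact, since it contains $\nub(a)$ with
finite index. The image of $N_\tau$ in $\Aut X$ is bounded and fixes $z$, so its
orbits in this open set are relatively compact. Thus $N_\tau$ is compact. As
$P\cap G_\tau$ is cocompact in the open subgroup $G_\tau$, so is $T^1$.

The group $P_a$ is compactly generated, being cocompact. Hence so are
$M_a/\nub(a)\cong P_a/\overline{N_a}$ and $T$. By (\ref{uni}) and Lemma \ref{cg},
$T^1$ is compactly generated, and so is $G_\tau$.

The group $K$ fixes a point of $X$. The stabiliser $O$ of this point in $G$ is
commensurate with every $G_\tau$. It acts on $B$ transitively with amenable
stabilisers, and it preserves a probability measure because its image in $\Aut X$
is bounded. So $O$ is amenable. Theorem \ref{amen} applies to the Gelfand pair
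$(O,K)$ and gives the open subgroup $D_\tau$ with the stated quotient.

The image of $N_\tau$ in $G_\tau/D_\tau$ is finite. It is normalised by
$M\cap T^1$, so it has finitely many conjugates. They generate a finite normal
subgroup by Dicman's lemma, and hence $N_\tau\subset D_\tau$. Finally, any cell and
any chamber at infinity lie in a common apartment. So the general case is conjugate
to the one just considered.
\end{proof}

\head{6. Conclusion}

\begin{proof}[Proof of Theorem 0.1]
We may factor out a compact normal subgroup. By the theorems of Kakutani--Kodaira
and Gleason--Yamabe, we can thus assume that $G$ is second countable and that $G^0$
is a Lie group without non-trivial compact normal subgroups. The group
$\bar G=G/G^0$ forms a Gelfand pair with any compact open subgroup containing the
image of $K$. Section 5 gives an action of $\bar G$, and hence of $G$, on a
building $X$. From now on $G^\flat$, $G_\tau$ and $D_\tau$ denote the preimages in
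$G$ of the corresponding subgroups of $\bar G$.

The group $D_\tau$ is almost connected. So it has a largest compact normal subgroup
$E_\tau$, and $D_\tau/E_\tau$ is a Lie group with finitely many components. The
group $E_\tau$ is also the largest compact normal subgroup of $G_\tau$. It meets
$G^0$ trivially, so it centralises $G^0$. Its image in $\bar G$ is open.

We claim that every unipotent $\bar x\in\bar G$ fixing $\tau$ lifts to $E_\tau$. A
conjugate of $\bar x$ lies in the image of $E_\tau$. So $\bar x$ has a lift $x$
that centralises $G^0$ and lies in a compact subgroup. By Lemma \ref{stab},
$x\in D_\tau$. Let $Z$ be the centraliser of $G^0$ in $D_\tau/E_\tau$. The centre
of $G^0$ is central of finite index in $Z$, and it has no non-trivial compact
subgroups. By Schur's theorem the commutator group of $Z$ is finite. So the
elements of $Z$ lying in compact subgroups form a finite subgroup. It is normal in
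$D_\tau/E_\tau$, hence trivial. Thus $x\in E_\tau$.

By Lemma \ref{stab}, $E_\tau$ is transitive on the alcoves containing $\tau$. In
particular, $G^\flat$ is transitive on all alcoves. Fix an alcove $\sigma$, and let
$\tau\subset\tau'$ be faces of it. Then $G_\tau=E_\tau G_{\tau'}$. The compact
group $E_\tau E_{\tau'}$ is therefore normal in $G_\tau$, so
$E_{\tau'}\subset E_\tau$. Also $E_\tau\cap G_{\tau'}\subset E_{\tau'}$. Hence
$G_\tau/E_\tau=G_\sigma/E_\sigma$, and the homomorphisms
$G_\tau\to G_\sigma/E_\sigma$ are compatible with each other.

The complex $X$ is simply connected, and $\sigma$ is a strict fundamental domain
for $G^\flat$. So $G^\flat$ is the direct limit of the groups $G_\tau$,
$\tau\subset\sigma$ \cite[II.12.21]{BH}. We obtain a homomorphism
$G^\flat\to G_\sigma/E_\sigma$, which is continuous because $G_\sigma$ is open. Let
$S$ be its kernel. Then $S\cap G_\tau=E_\tau$ for all cells $\tau$ of $X$. So $S$
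acts properly, is transitive on alcoves, and is generated by the groups $E_\tau$.
These groups are permuted by $G$, and hence $S$ is normal in $G$.

The group $L=G/S$ contains $G_\sigma/E_\sigma$ as an open subgroup of finite index.
This is a Lie group. Its group of components is a finite-by-(virtually abelian)
finitely generated group, so it is virtually abelian. This proves i). The map
$G_\sigma\to L$ is proper, $G\to L$ is surjective, and $S$ has cocompact image in
$\Aut X$. This proves iii).

The image of $S$ in $\bar G$ is open and normal. So it contains $\bar G^\dagger$,
and with it the groups $G_i$ of Lemma \ref{split}. If $X_i$ is a tree, let $S_i$ be
the intersection of the image of $S$ in $\Aut X$ with the factor $\Aut X_i$. It is
closed and doubly transitive on the ends. Otherwise set $S_i={\bf G}(k)^+$. This
group is simple \cite{Ti2}, and it is normal in $\Aut X_i$ with trivial
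centraliser. By Lemma \ref{mouf} it normalises the image of $G_i$, which is
non-trivial. So this image contains $S_i$. This proves ii).
\end{proof}

\begin{proof}[Proof of Theorem 0.2]
Here $L$ is discrete, finitely generated and virtually abelian. So it acts properly
and cocompactly by isometries on some $\rl^n$, and we apply iii). For a graph as in
the statement, let $G$ be its automorphism group and $K$ a vertex stabiliser. Then
$x^{-1}\in KxK$ for all $x$, so $(G,K)$ is a Gelfand pair.
\end{proof}

\begin{proof}[Proof of Theorem 0.3]
Let $G$ be such a group in a Gelfand pair. If $q=0$, then $S$ is compact and hence
trivial. So $G$ is a Lie group. It is connected, since an infinite virtually
abelian group is not simple. If $q>0$, then $S=G$ acts faithfully and properly on
$X$. It contains $S_1$ as a closed normal subgroup, so $G=S_1$. Conversely,
building groups occur in Gelfand pairs, and a connected simple Lie group with
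trivial centre forms a Gelfand pair with a maximal compact subgroup.
\end{proof}

\end{document}
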